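\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theorem}[proposition]{Theorem}

\newcommand{\eps}{\varepsilon}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\HH}{\mathbb H}
\newcommand{\JJ}{\mathcal J}
\newcommand{\KK}{\mathcal K}
\newcommand{\WW}{\mathcal W}
\newcommand{\pp}{\mathbf p}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

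\title{Fields generated by $j$-invariants of $\Q$-curves\\ and a uniform modular Mordell--Lang theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the Andr\'e--Oort theorem for $\C^n$ from singular moduli to the $j$-invariants of all $\Q$-curves. We also prove the modular Mordell--Lang theorem, in every dimension, with a bound independent of the heights of the elliptic curves involved. In particular, if $x_1,\dots,x_n$ are $j$-invariants of $\Q$-curves, then the degree of $\Q(x_1,\dots,x_n)$ over $\Q(x_1+\dots+x_n)$ is bounded in terms of $n$ alone.
\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

We call two complex numbers \textsl{isogenous} if they are the $j$-invariants of isogenous elliptic curves. A \textsl{$\Q$-curve} is an elliptic curve over $\Qb$ which is isogenous to each of its Galois conjugates. For $D\ge1$, let $\JJ_D$ be the set of algebraic numbers whose isogeny class has at most $D$ Galois conjugates. Thus $\JJ_1$ is the set of $j$-invariants of $\Q$-curves, and it contains all singular moduli. The set $\JJ_D$ contains the whole isogeny class of every number of degree at most $D$. A subvariety of $\C^n$ is \textsl{weakly special} if it is an irreducible component of a set defined by equations $X_i=c$ and modular equations $\Phi_N(X_i,X_k)=0$.

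Faye and Riffaut~\cite{FR} proved that, for singular moduli $x$ and $y$, the field $\Q(x,y)$ has degree at most $2$ over $\Q(x+y)$, and also over $\Q(xy)$ when $xy\neq0$. Other linear combinations are treated in~\cite{BFZ,Fo24}. The conjugates of $(x,y)$ over $\Q(x+y)$ lie on a line and have isogenous coordinates. So behind these results stands the problem of counting the points of a variety with coordinates in given isogeny classes. Following Andr\'e~\cite{An}, the qualitative form of this problem was solved by Pila and by Habegger and Pila.

\begin{theorem}[\cite{Pi11,HP12,Pi14}]
\label{thknown}
Let $V\subset\C^n$ be a variety. Let each of $\Lambda_1,\dots,\Lambda_n$ be either an isogeny class of algebraic numbers or the set of all singular moduli. Then $V\cap(\Lambda_1\times\dots\times\Lambda_n)$ is covered by finitely many weakly special subvarieties contained in $V$.
\end{theorem}

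For singular moduli the number of these subvarieties is bounded in terms of $n$ and the degree of $V$ \cite{Pi11}; see~\cite{Fo26} for recent effective results. Freitag and Scanlon~\cite{FS} obtained such a bound for transcendental isogeny classes. For algebraic classes without complex multiplication, the bounds coming from~\cite{HP12,Pi14} depend on the individual curves, through an isogeny estimate or an open image theorem. For tori and abelian varieties there is no such dependence \cite{ESS,GGK}.

This raises two questions. Can the dependence on the curves be removed? And does the Andr\'e--Oort theorem really need complex multiplication, or only the fact that the curves are isogenous to their conjugates? A special case of the second question is Pila's modular Fermat equation~\cite{Pi17}, which concerns the line $X_1+X_2=1$ and numbers isogenous to rational numbers; he solved it for isogenies of prime degree. We prove the following three theorems. In each of them, $B$ depends only on $n$, $\delta$ and $D$.

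\begin{theorem}
\label{thao}
Let $V\subset\C^n$ be defined by equations of degree at most $\delta$ over a number field of degree at most $D$. Then every point of $V\cap\JJ_D^n$ lies on a weakly special subvariety which is contained in $V$ and is given by equations $\Phi_N(X_i,X_k)=0$ with $N\le B$ and $X_i=c$ with $[\Q(c):\Q]\le B$.
\end{theorem}

\begin{theorem}
\label{thml}
Let $V\subset\C^n$ be defined by equations of degree at most $\delta$ with complex coefficients. Let $\Lambda_1,\dots,\Lambda_n$ be isogeny classes of algebraic numbers. Assume one of the following:
\begin{enumerate}
\item[\rm(a)] all the $\Lambda_i$ are contained in $\JJ_D$;
\item[\rm(b)] each $\Lambda_i$ contains a singular modulus or a number whose degree is not divisible by $2^D$.
\end{enumerate}
Then $V\cap(\Lambda_1\times\dots\times\Lambda_n)$ is covered by at most $B$ weakly special subvarieties contained in $V$.
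\end{theorem}

So a single bound, depending on $n$ and $\delta$, serves for all $\Q$-curves. The same is true for all elliptic curves over all number fields of odd degree.

\begin{theorem}
\label{thfield}
Let $F$ be a rational function in $n$ variables, of degree at most $\delta$, over a field $L\subset\C$. Let $x\in\JJ_D^n$ be a point where $F$ is defined, and assume that $F$ is not constant on any weakly special curve through $x$. Then
$$[L(x):L(F(x))]\le B.$$
The assumption always holds for $F=X_1+\dots+X_n$. It holds for $F=X_1\cdots X_n$ if no $x_i$ is zero.
\end{theorem}

In Theorem~\ref{thao} the constants $c$ cannot be confined to a finite set, because $\Q\subset\JJ_1$. Our proofs do not give an effective value of $B$, and we do not prove Theorem~\ref{thml} with $B$ independent of $D$.

The main obstacle is that, even for $\Q$-curves over quadratic fields, no bound is known for the least degree of an isogeny to the conjugate curve; see Elkies~\cite{El}. Hence the Galois orbits may be too small for point counting. After the preliminaries of Section~\ref{sprem}, we show in Section~\ref{sfields} that isogenies between conjugates are essentially the only ones which can be too large. In Section~\ref{sao} we prove Theorem~\ref{thao}: where point counting fails, these same isogenies yield an overdetermined system of equations of small degree. Theorems~\ref{thml} and~\ref{thfield} are proved in Section~\ref{sml}.

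Several ideas are borrowed. Section~\ref{sfields} combines the winding element of Mazur and Merel \cite{Ma,Me} with Mumford's inequality~\cite{Mu}; Parent~\cite{Pa} had already used the winding quotient to bound heights on $X_0(p)$. Lemma~\ref{linterp}, with its descent on the dimension, is a variant of the interpolation theorem of~\cite{OAI}, which belongs to the $G$-function tradition of Bombieri and Andr\'e. The action on trees in Subsection~\ref{sstrees} is that of Elkies~\cite{El}. Lemma~\ref{lcount} follows the Pila--Zannier strategy in the form given in~\cite{HP16}.

\section{Preliminaries}
\label{sprem}

We write $h$ for the absolute logarithmic height, and $d(x,y,\dots)$ for the degree over $\Q$ of the field generated by $x,y,\dots$. A sum $\sum_v$ runs over the places of a sufficiently large number field $K$, with the weights $[K_v:\Q_v]/[K:\Q]$ understood. For isogenous $x$ and $y$ we denote by $\deg(x,y)$ the least degree of an isogeny between the corresponding curves. In Sections~\ref{sprem} and~\ref{sfields} the letters $C$ and $c$ denote positive constants which may change from line to line. They, and the implied constants, are absolute unless the contrary is stated.

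We use the following known results.

\begin{itemize}
\item For isogenous algebraic numbers $x,y$ we have
\begin{equation}
\label{emw}
\deg(x,y)\ll\bigl(d(x,y)(1+h(x))\bigr)^3,\qquad h(y)\ll 1+h(x)+\log\deg(x,y).
\end{equation}
The first is the Masser--W\"ustholz estimate, see \cite[Th\'eor\`eme 1.4]{GR}. The second follows from the behaviour of the Faltings height under isogeny. The degree and the height of $\Phi_N$ are $O(N^2)$ \cite{Co}.

\item For isogenous singular moduli $x,y$, Siegel's class number bound gives
\begin{equation}
\label{ecm}
\deg(x,y)\le(2d(x,y))^C,\qquad h(x)\le(2d(x))^C.
\end{equation}

\item (Arithmetic B\'ezout theorem, see~\cite{KPS}.) Let an irreducible variety $V\subset\A^M$ and a polynomial, both over $\Qb$, have degree and height at most $\Delta$, where $\Delta\ge2$. Then the components of their intersection have degree and height at most $\Delta^C$, with $C=C(M)$. In particular, if a coordinate is constant on $V$, then its value has height at most $\Delta^C$.

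\item (Ax--Schanuel theorem \cite{PT}.) Let $\tau_1,\dots,\tau_k$, where $k\ge1$, be non-constant holomorphic maps from a disc to $\HH$, no two of them related by an element of $\mathrm{GL}_2^+(\Q)$. Then the $\tau_i$ and the $j(\tau_i)$ generate a field of transcendence degree at least $k+1$ over $\C$.

\item For an irreducible $A\subset\C^M$, let $\langle A\rangle$ be the smallest weakly special subvariety containing $A$. The \textsl{defect} of $A$ is $\dim\langle A\rangle-\dim A$. For every variety $\WW\subset\C^M$ there is $N_0$ with the following property \cite[Proposition 6.6]{HP16}. Every irreducible $A\subset\WW$ lies in an irreducible $A'\subset\WW$, of no greater defect, such that $\langle A'\rangle$ is given by constant coordinates and modular equations of level at most $N_0$.

\item (Point counting \cite[Corollary 7.2]{HP16}.) Let $Z\subset\R^a\times\R^b$ be definable in $\R_{\mathrm{an,exp}}$, and let $\eps>0$. Let $\Sigma\subset Z$ consist of points whose first projection is rational of multiplicative height at most $T$. If the second projection of $\Sigma$ has more than $c(Z,\eps)T^\eps$ elements, then there is a continuous path $[0,1]\to Z$, real analytic on $(0,1)$, whose first projection is semialgebraic, and whose second projection is non-constant and starts in the second projection of $\Sigma$.
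\end{itemize}

\section{Fields generated by isogenous $j$-invariants}
\label{sfields}

We need an isogeny estimate in which the height does not appear.

\begin{proposition}
\label{pisog}
Let $x,y$ be isogenous algebraic numbers which are not singular moduli. Then some conjugate $x^\sigma$ of $x$ over $\Q$ is isogenous to $y$ and satisfies $\deg(x^\sigma,y)\le(2d(x,y))^C$.
\end{proposition}

Until the end of its proof, $N$ is a large multiple of $4$. Put $\Gamma=\Gamma_0(N)$, $Y=Y_0(N)$ and $X=X_0(N)$, and let $J$ be the Jacobian of $X$. A point of $Y$ is a pair $(E,\mathcal C)$, with $\mathcal C\subset E$ cyclic of order $N$. Let $w=\mat0{-1}N0$, and let $\psi\ge N$ be the degree of $j$ on $X$. Let $\lambda(\tau)$ be the value of Legendre's function at $2\tau$. It identifies $Y_0(4)$ with $\mathbb P^1\smallsetminus\{0,1,\infty\}$, it is \'etale on $Y$, and
\begin{equation}
\label{ej}
j=\frac{16(1+14\lambda+\lambda^2)^3}{\lambda(1-\lambda)^4}.
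\end{equation}
For $z,z'\in Y(\Qb)$ put $h_z=2+h(\lambda(z))$. Let $\langle z,z'\rangle$ be the N\'eron--Tate pairing of the classes of $z-j^*(\infty)/\psi$ and $z'-j^*(\infty)/\psi$.

\subsection{An identity in the Jacobian}

Let $R$ be the ring of integer matrices $\mat abcd$ with $N\mid c$. Then $R'=wR$ consists of the matrices with $N\mid a,c,d$. Define correspondences on $X$ by
$$
T_nz=\sum_{\gamma\in\Gamma\backslash R,\ \det\gamma=n}\gamma z,\qquad T_n'=wT_n.
$$
The terms of $T_n(E,\mathcal C)$ correspond to the isogenies $E\to E'$ of degree $n$ together with a cyclic group $\mathcal C'$ of order $N$ containing the image of $\mathcal C$. Sorting them by the order $e$ of the intersection of $\mathcal C$ with the kernel, we find
\begin{equation}
\label{edegT}
\deg T_n\le\sum_{e\mid n}\sigma_1(e)\sigma_1(n/e)\ll_\eps n^{1+\eps}.
\end{equation}
If $(E',\mathcal C')$ occurs in $T'_n(E,\mathcal C)$, then there is an isogeny $E/\mathcal C\to E'$ of degree $n$.

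\begin{lemma}
\label{lwind}
For $Z\in J(\Q)\otimes\R$ and $t>0$ we have
$$
\sum_{n\ge1}\frac{e^{-2\pi nt}}n\,T_nZ=\sum_{n\ge1}\frac{e^{-2\pi n/(Nt)}}n\,T'_nZ.
$$
\end{lemma}

\begin{proof}
We use the classical theta kernel. For $\gamma=\mat abcd\in M_2(\R)$ and $\tau,\tau'\in\HH$ put $P=a\tau+b-\overline{\tau'}(c\tau+d)$ and $Q=a\tau+b-\tau'(c\tau+d)$, and let
$$
\varphi_t(\gamma)=\overline P^{\,2}\exp\Bigl(-\pi t\,\frac{|P|^2+|Q|^2}{2\Im\tau\Im\tau'}\Bigr).
$$
For $\tau=\tau'=i$ this is a harmonic quadratic polynomial times $e^{-\pi t(a^2+b^2+c^2+d^2)}$. Its Fourier transform, for the bilinear form $ad'+da'-bc'-cb'$, is $-t^{-4}\varphi_{1/t}$. The action of $\SL_2(\R)^2$ gives the same for all $\tau,\tau'$. The lattice $R$ has covolume $N$ and dual $N^{-1}R'$. By Poisson summation,
$$
\sum_{\gamma\in R}\varphi_t(\gamma)=-N^{-3}t^{-4}\sum_{\gamma\in R'}\varphi_{1/(N^2t)}(\gamma).
$$
Multiply by $f(\tau')$, where $f\in S_2(\Gamma)$, integrate over $\Gamma\backslash\HH$ for the hyperbolic measure, and unfold. The orbits with $\det\gamma=0$ contribute nothing, since $f$ is cuspidal. By the mean value property, those with $\det\gamma<0$ contribute nothing, and an orbit with $\det\gamma=m>0$ contributes $-8(\Im\tau)^2t^{-1}e^{-2\pi mt}(f|_2\gamma)(\tau)$. So the operators $A(t)=\sum e^{-2\pi nt}T_n$ and $A'(t)=\sum e^{-2\pi nt}T'_n$ on $S_2(\Gamma)$ satisfy
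$$
A(t)=-\frac1{Nt^2}A'\Bigl(\frac1{Nt}\Bigr).
$$
Hence the difference of the two operators in the lemma is $2\pi\int_0^\infty A(t)\,dt$. This is the value at $s=1$ of the entire function $\sum T_nn^{-s}$.

On the isotypic component of a newform $f$ of level dividing $N$, this series is an Euler product. Its factors are local Godement--Jacquet integrals, so it equals $L(f,s)$ times a matrix of polynomials in the $p^{\pm s}$ with $p\mid N$ \cite[Theorem 3.3]{GJ}. Therefore the difference vanishes on the isotypic factors of $J$ with $L(f,1)=0$. The other isotypic factors have finitely many rational points, by the theorem of Kolyvagin and Logachev \cite{KL}, \cite[Corollary 14.3]{Ka}.
\end{proof}

\subsection{The N\'eron--Tate pairing}

Let $v$ be a place and $z\in Y(\C_v)$. Put $\rho_v(z)=\min\{|\lambda(z)|_v,|1-\lambda(z)|_v\}$.

We attach a cusp to $z$ as follows. If $v$ is infinite, write $z=\gamma\tau_0$ with $\gamma\in\SL_2(\Z)$ and $\tau_0$ in the standard fundamental domain, and take $\gamma\infty$. If $v$ is finite and $|j(z)|_v>1$, then $z$ lies in an open disc around a cusp. This disc has the coordinate $q^{1/e}$, where $q$ is the Tate parameter and $e$ is the width of the cusp. In both cases put $\kappa_v(z)=e^{-1}\log^+|j(z)|_v$, with $e$ the width. Otherwise put $\kappa_v(z)=0$. For algebraic $z$ we claim that
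\begin{equation}
\label{ekappa}
\sum_v\kappa_v(z)\ll N^{-1/4}h_z.
\end{equation}
Indeed, write $E=\C_v^\times/q^\Z$ and $k=\#(\mathcal C\cap\mu_N)$. Then $e\ge N/k^2$, so the places with $k\le N^{1/3}$ contribute $O(N^{-1/3}h_z)$. The curve $E/\mathcal C[k]$ has parameter $q^k$. So, by~\eqref{emw}, the places with a given $k$ contribute $O((h_z+\log N)/k)$. Summing over the divisors $k>N^{1/3}$ of $N$ gives~\eqref{ekappa}.

Put $r_v=1$ for infinite $v$ and $r_v=|N|_v^{C_0}$ for finite $v$, where $C_0$ is a large constant.

\begin{lemma}
\label{ldisc}
The map $\lambda$ has an analytic inverse through $z$ on the open disc with centre $\lambda(z)$ and radius $r_v\rho_v(z)$. If $v$ is finite and $|j(z)|_v>1$, then its image is a disc of radius at least $r_v^2|q(z)|_v^{1/e}$ in the coordinate $q^{1/e}$.
\end{lemma}

\begin{proof}
For infinite $v$ the disc is simply connected and avoids $0$ and $1$. Let $v$ be finite. If $|j(z)|_v>1$, then by~\eqref{ej} the function $q/q(z)$ maps our disc isomorphically onto a disc around $1$ of radius $r_v$, up to a bounded factor when $v\mid2$. The binomial series for the $e$-th root converges there, because $e\mid N$. This proves both assertions in this case.

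If $|j(z)|_v\le1$, then the curves parametrised by the disc form an elliptic scheme over its ring of integral functions. (When $v\mid2$ one first makes a change of Weierstrass coordinates with bounded denominators.) Extend a generator of $\mathcal C$ to a section $S$. Then $NS$ lies in the formal group and vanishes at the centre. After shrinking the radius by $|N|_v^2$, its parameter is smaller than $|N|_v^2$. There the formal multiplication by $N$ has an analytic inverse, so we can correct $S$ to a section of order $N$.
\end{proof}

Let $D_v(z)$ be the image of this inverse. For $z'\ne z$ put
$$
m_v(z,z')=\log\frac{r_v\rho_v(z)}{|\lambda(z')-\lambda(z)|_v}\quad\text{if }z'\in D_v(z),
$$
and $m_v(z,z')=0$ otherwise. For algebraic points put $m(z,z')=\sum_vm_v(z,z')$.

The local error terms will be measured by $b_v$. For finite $v$ it is $\log|N|_v^{-1}$. For infinite $v$ it is $\log N+\log(2+M_v)$, where $M_v$ is the maximum of $\log^+|j|_v$ at $z,z',wz,wz'$. By~\eqref{emw} and the concavity of the logarithm,
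\begin{equation}
\label{eb}
\sum_vb_v\ll\log(Nh_zh_{z'}).
\end{equation}

\begin{lemma}
\label{lpair}
For distinct $z,z'\in Y(\Qb)$ we have
\begin{align}
\langle z,z'\rangle&\le C(h_z+h_{z'}+\log N)/N,\label{eup}\\
\langle z,z'\rangle&\ge-m(z,z')-CN^{-1/4}(h_z+h_{z'})-C\log(Nh_zh_{z'}),\label{elow}\\
\langle z,z\rangle&\ge h_z/2-C\log N.\label{eself}
\end{align}
\end{lemma}

\begin{proof}
On any modular curve let $\mu_v$ be the following probability measure. For infinite $v$ it is the normalised hyperbolic measure. For finite $v$ it is the normalised pull-back, to the Berkovich curve, of the Dirac mass at the Gauss point of the $j$-line. Let $g_v$ be the Green function of $\mu_v$, with mean zero and with singularity $-\log|\cdot|_v$ on the diagonal \cite{Zh,Th}. On divisors of degree zero with disjoint supports, the N\'eron--Tate pairing is $-\sum_vg_v$ \cite{Gr}. For a covering $\pi$ of modular curves, comparison of Laplacians and means gives
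\begin{equation}
\label{etrace}
g_v(z,\pi^*a)=g_v(\pi z,a).
\end{equation}
On the $j$-line, $g_v(a,a')=-\log|a-a'|_v+\phi_v(a)+\phi_v(a')$. Here $\phi_v=\log^+|j|_v$ for finite $v$, and $\phi_v=-\log(|\Delta(\tau)|(\Im\tau)^6)+\mathrm{const}$ for infinite $v$. Replace $j^*(\infty)$ by general fibres of $j$, and use~\eqref{etrace} and the product formula. We obtain
\begin{equation}
\label{eNT}
\langle z,z'\rangle=-\sum_vg_v(z,z')+O\bigl((h_z+h_{z'})/\psi\bigr).
\end{equation}
This remains true for $z'=z$ if $g_v(z,z)$ is read as the limit of $g_v(z,z')+\log|\lambda(z')-\lambda(z)|_v$ as $z'\to z$ \cite[\S5]{Gr}. We shall prove that
\begin{equation}
\label{egreen}
-Cb_v/\psi\le g_v(z,z')\le m_v(z,z')+C\bigl(\kappa_v(z)+\kappa_v(z')+b_v\bigr).
\end{equation}
With \eqref{ekappa}, \eqref{eb} and~\eqref{eNT} this gives \eqref{eup} and~\eqref{elow}. Letting $z'\to z$, it also gives~\eqref{eself}, because $-\sum_v\log\rho_v(z)=h_z+O(1)$.

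\smallskip\noindent\textsl{Infinite places.} Let $K_s$ be the heat kernel of $\Gamma\backslash\HH$, a surface of area $\mathcal A=\pi\psi/3$. Then $g_v=2\pi\int_0^\infty(K_s-1/\mathcal A)\,ds$. Put $\beta=1+\kappa_v(z)$ and $\beta'=1+\kappa_v(z')$. The lifts of $z$ to $\HH$ are at mutual distance $\gg1/\beta$. A ball of radius $r$ contains $O(1+r\beta)$ of them if $r\le1$, and $O(e^r\beta)$ in general. The heat kernel of $\HH$ at distance $r$ is at most $(4\pi s)^{-1}e^{-r^2/4s}$. Hence $K_1(z,z)\ll\beta$ and
$$
2\pi\int_0^1K_s(z,z')\,ds\le\log^+\frac1{\operatorname{dist}(z,z')}+O(\beta).
$$
By Selberg's eigenvalue bound~\cite{Se}, $K_s(z,z')-1/\mathcal A\ll e^{-3s/16}\sqrt{\beta\beta'}$ for $s\ge1$. Using this for $s\ge Cb_v$, and $K_s\ge0$ for smaller $s$, we get the lower bound in~\eqref{egreen}. We also get $g_v\le\log^+(1/\operatorname{dist})+O(\beta+\beta')$. On the disc with centre $\lambda(z)$ and radius $\rho_v(z)/2$, the hyperbolic density of $\C\smallsetminus\{0,1\}$ is $\gg e^{-b_v}/\rho_v(z)$. Therefore $\log^+(1/\operatorname{dist})\le m_v+O(b_v)$, and the upper bound follows.

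\smallskip\noindent\textsl{Finite places, lower bound.} By the maximum principle, $g_v$ attains its minimum when both arguments lie in the support of $\mu_v$. If $v\nmid N$, the support is one point and the minimum is $0$. Let $v\mid p$, where $p^k$ exactly divides $N$. By~\eqref{etrace} it suffices to prove the bound on $X(N)$, with $\psi$ replaced by the degree $\tilde\psi$ of $j$ on $X(N)$.

There the support of $\mu_v$ consists of points $\eta_H$, indexed by the cyclic subgroups $H\subset(\Z/p^k)^2$ of order $p^k$ \cite[Theorem 13.7.6]{KM}. The disc around a cusp is attached to $\eta_H$ when $H$ corresponds to $\mu_{p^k}$ on the Tate curve. Consider the modular unit
$$
\Psi=\frac{\Delta(E/H)^p}{\Delta(E/pH)\,\Delta(E)^{p-1}},
$$
the differentials being compatible with the quotient maps. At a cusp, the order of $\Delta(E/H)$ is $\#(H\cap\mu_N)^2/\#H$ times that of $\Delta(E)$. So $\operatorname{div}\Psi=\mathfrak a-(p-1)j^*(\infty)$, where $\mathfrak a$ is supported on the cusps attached to $\eta_H$. On the set $|j|_v\le1$ we have $g_v(j^*(\infty),\cdot)=0$, and hence
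$$
(p-1)\tilde\psi\,g_v(\eta_H,\cdot)=-\log|\Psi|_v+\mathrm{const}.
$$
On this set the curves have good reduction, so $\bigl|\log|\Psi|_v\bigr|\le12(p+1)k\log p$. Since $g_v(\eta_H,\cdot)$ has mean zero, it is $O(b_v/\tilde\psi)$ on the support of $\mu_v$, as required.

\smallskip\noindent\textsl{Finite places, upper bound.} By~\eqref{etrace} and the lower bound, $g_v$ exceeds by at most $O(b_v)$ the pull-back of the Green function of the $\lambda$-line, and likewise that of the $j$-line. Let $\eta$ be the boundary point of $D_v(z)$. The maximum principle on $D_v(z)$ gives $g_v(z,z')\le m_v(z,z')+g_v(\eta,z')$. If $|j(z)|_v\le1$, comparison with the $\lambda$-line gives $g_v(\eta,z')\le Cb_v$. Otherwise let $\eta_0$ be the boundary point of the disc around the cusp. The maximum principle on that disc and Lemma~\ref{ldisc} give $g_v(\eta,z')\le\kappa_v(z)+Cb_v+g_v(\eta_0,z')$. Finally, $g_v(\eta_0,z')\le Cb_v$ by comparison with the $j$-line.
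\end{proof}

\subsection{An interpolation lemma}

It remains to bound $m(z,z')$. In this subsection and the next, $x$ and $y$ denote coordinates on $\mathbb P^1\smallsetminus\{0,1,\infty\}$. Put $\theta=x\,d/dx$ and $\xi=x/(1-x)$. Legendre's hypergeometric equation, which is invariant under $x\mapsto1-x$, reads
$$
\theta\Pi=\mat01{\xi/4}\xi\Pi.
$$
We take for $\Pi(x)$ a period matrix. The ratio of the entries of its first row is then the uniformising variable, and $\det\Pi=\mathrm{const}/(1-x)$. Write
$$
\Pi(x(1+t))=\Theta(\xi,t)\Pi(x),\qquad \Theta(\xi,t)=\sum_k\Theta_k(\xi)t^k.
$$
We have $(k+1)\Theta_{k+1}=\theta\Theta_k+\Theta_k\mat01{\xi/4}\xi-k\Theta_k$ and $\theta\xi=\xi+\xi^2$. So $\Theta_k$ has degree at most $k$ and coefficients bounded by $C^k$, and $4^kk!\,\Theta_k$ has integer coefficients.

Consider $\A^9$ with coordinates $t,\xi,\eta,s$ and the free entries of $\alpha=\mat10**$ and $\beta=\mat*0**$. Put
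$$
F=\Theta(\eta,st)\,\alpha-\beta\,\Theta(\xi,t)=\sum_kF_kt^k.
$$
The entries of $F_k$ have degree at most $2k+1$ in the eight coordinates other than $t$. Define the rational functions
$$
x=\frac\xi{1+\xi},\qquad y=\frac\eta{1+\eta},\qquad x'=x(1+t),\qquad y'=y(1+st).
$$

\begin{lemma}
\label{linterp}
Let $\pp\in\A^9(\Qb)$ be a point where $t\ne0$ and $x,y,x',y'\notin\{0,1,\infty\}$. Let $S$ be a finite set of places. For $v\in S$ let $a_v>0$, with $a_v\ge1$ if $v$ is infinite, and assume that
$$
\|\pp\|_v\le e^{a_v},\qquad|t(\pp)|_v\le e^{-2a_v},\qquad\|F_k(\pp)\|_v\le e^{(k+1)a_v}\quad(k\ge0),
$$
and that $F(\pp)=0$ in $\C_v$. Let $U\ge2$. Then either
\begin{equation}
\label{einterp}
\sum_{v\in S}\log|t(\pp)|_v^{-1}\le\frac{h(\pp)}U+U^C\Bigl(1+\sum_{v\in S}a_v\Bigr),
\end{equation}
or $\pp$ lies on an irreducible variety $V$ of degree at most $U^C$ such that $t$ is not constant on $V$, and $F$ vanishes identically on a complex analytic branch of $V$ at a point with $t=0$.
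\end{lemma}

\begin{proof}
Let $V\ni\pp$ be irreducible of dimension $k$, with degree and height at most $\Delta$, where $\Delta\ge U$. We show that either one of the alternatives holds with $\Delta^C$ in place of $U^C$, or some polynomial of degree and height at most $\Delta^C$ vanishes at $\pp$ but not on $V$. Starting from $\A^9$ and using the arithmetic B\'ezout theorem, we then finish in at most ten steps.

If $t$ is constant on $V$, its value has height at most $\Delta^C$, and the first alternative holds. Assume that $t$ is not constant and that the second alternative fails. Let $A=\Qb[V]$, and let $\tilde A$ be its normalisation. There are at most $\Delta$ prime divisors of $\tilde A$ dividing $t$; let $\nu$ run over their valuations.

First we bound $\nu(F)$. Restrict to the normalisation of a general linear curve section of $V$. It has genus at most $\Delta^2$. On it $\Theta(\xi,t)=\Pi(x')\Pi(x)^{-1}$, and similarly for $y$. So the analytic continuations of an entry of $F$ span a space of dimension at most $8$. They are holomorphic outside $O(\Delta)$ points, where they have moderate growth of order $O(\Delta)$. Counting the zeros and poles of the Wronskian of this space (Fuchs's relation), we see that a non-zero entry vanishes to order at most $e$, for an integer $e\le\Delta^C$. Hence some combination $f$ of the entries of $F$, with integer coefficients at most $\Delta$, satisfies $\nu(f)\le e$ for every $\nu$.

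Put $I_M=A\cap t^M\tilde A$. Let $W_{b,M}\subset A/I_M$ be spanned by the products of $t^i$ with monomials of degree at most $b+2i$ in the other coordinates, for $0\le i<M$. Multiplication by $f$ maps $W_{b-1,M}$ to $W_{b,M}$, and its kernel lies in $I_{M-e}/I_M$. So its cokernel has dimension at most
$$
\dim W_{b,M}-\dim W_{b-1,M-e}.
$$
Let $a\ge e$ be an integer, put $M_0=\lceil2Ua\rceil$, and take $(b,M)=(a+i,M_0+ie)$ for $1\le i\le M_0/e$. These differences telescope, and $\dim W_{b,M}\le\Delta(9M_0)^k$ by the upper bound for Hilbert functions~\cite{Ch}. So one of the cokernels has dimension $O(e\Delta M_0^{k-1})$. The polynomials of degree at most $a$ span a subspace of $A$ of dimension at least $a^k/k!$. Taking for $a$ a sufficiently large fixed power of $\Delta$, we find a non-zero $G_0\in A$ of degree at most $a$ such that
$$
G_0=G_1f_{<M}+t^Mu,\qquad u\in\tilde A,\qquad\deg G_1\le\Delta^C.
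$$
Here $f_{<M}$ is the truncation of $f$ modulo $t^M$.

Choose a linear Noether normalisation $\pi\colon V\to\A^k$ of degree $\deg V$, with integer coefficients at most $\Delta^C$, and a linear primitive element. Let $\mathfrak d$ be the derivative of the minimal polynomial of this element, evaluated at the element. By Euler's trace formula, $\mathfrak du$ is represented by a polynomial. Its degree is at most $\Delta^C$, since $u$ is a quotient of two polynomials of degree at most $\Delta^C$. Multiplying by $\mathfrak d$, we obtain polynomials $G,G',G''$ such that, on $V$,
\begin{equation}
\label{eaux}
0\ne G=G'f_{<M}+G''t^M,\qquad\deg G\le2a,\qquad\deg G',\deg G''\le\Delta^C.
\end{equation}

We may choose them of height at most $\Delta^C$. Indeed, a polynomial of degree $l$ vanishes on $V$ as soon as it vanishes on $\pi^{-1}(\{0,\dots,l\deg V\}^k)$, as one sees by taking its norm. For $l\le\Delta^C$ these points have height at most $\Delta^C$. So the equality in~\eqref{eaux} is a linear system whose size and height are at most $\Delta^C$. By Cramer's rule its solutions have a basis of height at most $\Delta^C$, and some basis vector has $G\ne0$ on $V$.

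Let $v\in S$. Since $f(\pp)=0$, the value $f_{<M}(\pp)$ is minus the tail of the series. So~\eqref{eaux} gives
$$
\log|G(\pp)|_v\le M\log|t(\pp)|_v+\Delta^Ca_v+c_v,
$$
where the $c_v\ge0$ account for the coefficients and $\sum_vc_v\le\Delta^C$. At the other places we use $\deg G\le2a$. If $G(\pp)\ne0$, the product formula and $M\ge2Ua$ give the first alternative. If $G(\pp)=0$, then $G$ is the required polynomial.
\end{proof}

\subsection{Distinct points are not close}

\begin{lemma}
\label{lgap}
For distinct $z,z'\in Y(\Qb)$ and $2\le U\le N^c$ we have
$$
m(z,z')\ll\frac{h_z+h_{z'}}U+U^C\log\bigl(Nd(z,z')h_zh_{z'}\bigr).
$$
\end{lemma}

\begin{proof}
We may assume that $\lambda(z)\ne\lambda(z')$, since otherwise $m(z,z')=0$. Let $x$ be $\lambda$ or $1-\lambda$, and let $y$ be $\lambda\circ w$ or $1-\lambda\circ w$. Put $\eta=y/(1-y)$ and $y_1=\theta y/y$. The uniformising variables for $x$ and $y$ differ by a M\"obius transformation. So, as functions on $\HH$,
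\begin{equation}
\label{eg0}
\Pi(y)g_0=\omega\alpha\,\Pi(x),\qquad\alpha=\begin{pmatrix}1&0\\ \theta\omega/(\omega y_1)&1/y_1\end{pmatrix},
\end{equation}
for a constant matrix $g_0$ and a function $\omega$. Taking determinants and scaling $g_0$, we find
$$
\omega^2=y_1\frac{1-x}{1-y},\qquad 2\,\frac{\theta\omega}\omega=\frac{\theta y_1}{y_1}-\xi+\eta y_1.
$$
Thus $\alpha$ and $\omega^2$ are regular on $Y$. Define $\pp$ by giving $\xi,\eta,\alpha$ their values at $z$, and putting
$$
t=\frac{x(z')}{x(z)}-1,\qquad st=\frac{y(z')}{y(z)}-1,\qquad\beta=\pm\frac{\omega(z')}{\omega(z)}\,\alpha(z').
$$
There are at most eight such points, according to the choice of $x$, $y$ and the sign. If $z'$ is regarded as a variable point near $z$, then~\eqref{eg0} gives $F=0$ as an identity of power series in $t$.

At a place $v$ choose $x$ and $y$ so that $|\xi(z)|_v,|\eta(z)|_v\le1$. By Lemma~\ref{ldisc}, $y$ is an analytic function of $t$ for $|t|_v<r_v$, and it omits $0$ and $1$. It follows that $|y/y(z)-1|_v<1$ for $|t|_v<e^{-Cb_v}$. For finite $v$ this holds because $y$ has no zeros, and for infinite $v$ by Schottky's theorem. Cauchy's estimates bound $y_1(z)$ and $\theta y_1(z)$ by $e^{Cb_v}$. Exchanging $x$ and $y$ by means of $w$ gives the same bound for $1/y_1(z)$.

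A change in the choice of $x$ or $y$ alters these quantities by fixed expressions in $\xi^{\pm1}$ and $\eta^{\pm1}$. Summing the local bounds, for $z$ and for $z'$, we obtain
$$
h(\pp)\ll h_z+h_{z'}+\log N
$$
for each of the eight points.

Put $a_v=C_1b_v$ for infinite $v$, and $a_v=C_1(b_v+\log p/(p-1))$ for $v\mid p$, with $C_1$ large. If $m_v(z,z')\ge2a_v$, then the identity $F=0$ converges at $z'$. For the correct sign, $\pp$ then satisfies the hypotheses of Lemma~\ref{linterp} at $v$; the bound for $\beta$ comes from the identity itself. The finite places with $m_v>0$ lie above $O(d(z,z')(h_z+h_{z'}))$ primes. Hence, by~\eqref{eb},
$$
\sum_{m_v>0}a_v\ll\log\bigl(Nd(z,z')h_zh_{z'}\bigr).
$$
This disposes of the places with $m_v<2a_v$. If~\eqref{einterp} holds for all eight points, we are done.

Suppose then that some $\pp$ lies on a variety $V$ as in the second alternative. On a non-empty open subset of the smooth locus of $V$ we have
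$$
g:=\Pi(y)^{-1}\alpha\,\Pi(x)=\Pi(y')^{-1}\beta\,\Pi(x').
$$
Continuation along a loop multiplies the four period matrices on the right by constant matrices $\gamma_x,\gamma_y,\gamma_{x'},\gamma_{y'}$. Therefore $g\,\gamma_{x'}\gamma_x^{-1}g^{-1}=\gamma_{y'}\gamma_y^{-1}$. The group generated by the matrices $\gamma_{x'}\gamma_x^{-1}$ is normalised by all $\gamma_x$ and all $\gamma_{x'}$. As $t$ is not constant, one of $x,x'$ is not constant, and its monodromy is Zariski dense in $\SL_2$. So this group is either central or Zariski dense.

If it were central, the two families of elliptic curves would have the same monodromy on a finite cover. By the theorem of the fixed part \cite[\S4]{De} they would have the same period ratio. This would give $x=x'$ and $t=0$ on $V$, which is false. So the group is dense, and $g$ is constant up to a scalar factor.

Every determination of $g$ is then locally constant up to a scalar. Assume that $x$ is not constant; otherwise argue with $x',y',\beta$ and $z'$. Near $\pp$, a suitable determination of $g$ is proportional to $g_0$, by~\eqref{eg0} and continuity. Comparing first rows, we see that $(x,y)$ maps $V$ dominantly to the curve $(x,y)(Y)$. This curve is birational to $X$, so its degree is at least $\psi/6$. Hence $N\ll\deg V\le U^C$, which is false if $c$ is small and $N$ is large.
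\end{proof}

\subsection{Proof of Proposition~\ref{pisog}}

We return to the $j$-invariants $x,y$ of the proposition. The cyclic isogeny between their curves is unique up to sign, so it defines a point of $Y_0(\deg(x,y))$ over $\Q(x,y)$. Lift it to $z=(E,\mathcal C)\in Y_0(N)$, where $N=4\deg(x,y)$. Let $z_1,\dots,z_d$ be the conjugates of $z$, so that $d\le6d(x,y)$.

Fix a small absolute constant $\vartheta>0$. We may assume that $N$ is large and that $d\le N^\vartheta$, since otherwise $\sigma=1$ will do. If some $z_i$ occurs in $T_n'z$ with $n\le10^4d$, then a conjugate of $x$ is linked to $y$ by an isogeny of degree $4n$, and we are done. Assume that this does not happen.

Put $t=N^{-2\vartheta}$ and $U=N^{6\vartheta}$. Apply Lemma~\ref{lwind} to $Z=\sum_i(z_i-j^*(\infty)/\psi)$, and pair both sides with $Z$. Each point $z'$ occurring in $T_nz_k$ or $T'_nz_k$ satisfies $h_{z'}\ll h_z+\log(nN)$ and $d(z_i,z')\le d^2\deg T_n$.

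On the left, the terms $\langle z_i,z_i\rangle$ with $n=1$ contribute at least $e^{-2\pi}d\,\langle z,z\rangle$. The other terms with equal arguments are non-negative. To the remaining terms apply~\eqref{elow} and Lemma~\ref{lgap}. By~\eqref{edegT}, the left side is at least
$$
e^{-2\pi}d\,\langle z,z\rangle-Cd^2t^{-2}\bigl(h_z/U+U^C\log(Nh_z)\bigr).
$$

On the right, fix $i$ and $k$. As there is no complex multiplication, the $n$ for which $z_i$ occurs in $T'_nz_k$ have the form $n_0l^2$, with a fixed $n_0>10^4d$, and the multiplicity is $1$. To all other terms apply~\eqref{eup}. So the right side is at most
$$
2\cdot10^{-4}d\,\langle z,z\rangle+Cd^2tN^{\vartheta/2}h_z.
$$

Since $e^{-2\pi}>10^{-3}$, these two bounds and~\eqref{eself} give
$$
h_z\ll N^{-\vartheta/2}h_z+N^{C_2\vartheta}\log h_z,
$$
where $C_2$ does not depend on $\vartheta$. Hence $h_z\ll N^{2C_2\vartheta}$. But $N\ll(dh_z)^3$ by~\eqref{emw}. For small $\vartheta$ and large $N$ this is a contradiction. \qed

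\subsection{The shape of an isogeny class}
\label{sstrees}

Let $\Lambda$ be an isogeny class of algebraic numbers without complex multiplication, and let $G_\Lambda$ be its stabiliser in $\Gal(\Qb/\Q)$. Following~\cite{El}, identify $\Lambda$ with the restricted product, over all primes $p$, of the vertex sets of the trees of $p$-isogenies. Then $\deg(x,y)=\prod_pp^{\operatorname{dist}_p(x,y)}$, and $G_\Lambda$ acts isometrically on each tree.

Fix an element of $\Lambda$, and let $c_p$ be the centre of its finite orbit in the $p$-th tree. It is a vertex or the midpoint of an edge. The latter happens for a finite set $P$ of primes. Let $\KK\subset\Lambda$ be the set of elements lying within $1/2$ of $c_p$ for every $p$. We identify $\KK$ with $\F_2^P$. Then
$$
\log\deg(u,u')=\|u-u'\|,\qquad\text{where}\quad\|u\|=\sum_{u_p\ne0}\log p.
$$
The group $G_\Lambda$ acts on $\KK$ by translations, through a homomorphism $\eps\colon G_\Lambda\to\F_2^P$. Let $W$ be its image. For $x\in\Lambda$ let $\hat x$ be the nearest element of $\KK$.

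\begin{corollary}
\label{cshape}
Let $x\in\Lambda$.
\begin{enumerate}
\item\label{i1} The order of $W$ divides $d(x)$, and $\deg(x,\hat x)\le(2d(x))^C$.
\item\label{i2} Every vector of $\F_2^P$ is within $C\log(2d(x))$ of $W$.
\item\label{i3} The class $\Lambda$ is a union of $\#W$ parts, on each of which $\deg(y,y')\le(2d(y,y'))^C$.
\item\label{i4} The number of elements of degree at most $e$ in any isogeny class is bounded in terms of $e$.
\end{enumerate}
\end{corollary}

\begin{proof}
An automorphism fixing $x$ belongs to $G_\Lambda$ and fixes $\hat x$. So $\hat x\in\Q(x)$. All elements of $\KK$ generate the same field, and its degree is $\#W$ times the index of $G_\Lambda$. For $\sigma\in G_\Lambda$, the points $x^\sigma$ and $x$ are equally far from $\KK$, so $\deg(x^\sigma,\hat x)\ge\deg(x,\hat x)$. Now Proposition~\ref{pisog} gives~(\ref{i1}). Applied to two elements of $\KK$, it gives~(\ref{i2}). For~(\ref{i3}), sort the $y\in\Lambda$ by an element of $W$ nearest to $\hat y$. Finally, (\ref{i4}) follows from (\ref{i1}) and~(\ref{i3}), and from~\eqref{ecm} for singular moduli.
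\end{proof}

\section{Proof of Theorem~\ref{thao}}
\label{sao}

We argue with sequences of counterexamples. Fix a non-principal ultrafilter on the set of indices $\nu=1,2,\dots$. The words ``almost all'' and ``bounded'', the limits, and the symbols $O$ and $o$ refer to it. We usually omit the index $\nu$.

Let $\Omega$ be the field of sequences of complex numbers modulo the ultrafilter. Let $\Omega_a$ be the subfield of sequences of algebraic numbers, and $\Omega_b\subset\Omega_a$ the subfield of those of bounded degree. All three are algebraically closed. A subset of $\Omega^n$ is \textsl{internal} if it is given by a sequence of subsets of $\C^n$. By countable saturation, an internal Zariski dense subset of an irreducible variety contains a point which is generic over any given countable field of definition.

Call $x,y\in\Omega$ \textsl{close} if $\Phi_N(x,y)=0$ for some fixed $N$, and \textsl{distant} otherwise. Closeness is an equivalence relation. We will prove the following statement.

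\begin{theorem}
\label{thindep}
Let $x_1,\dots,x_r\in\Omega_a\smallsetminus\Omega_b$ be pairwise distant sequences of elements of $\JJ_D$. Then they are algebraically independent over $\Omega_b$.
\end{theorem}

This implies Theorem~\ref{thao}. Indeed, let $(V_\nu,x_\nu)$ be a counterexample for $B=\nu$. We obtain a variety $V$ over $\Omega_b$ and a point $x$ on it. Let $Z\subset V$ be the locus of $x$ over $\Omega_b$. By Theorem~\ref{thindep}, its dimension is the number of closeness classes of coordinates of $x$ outside $\Omega_b$. So $Z$ is the product of a point with coordinates in $\Omega_b$ and a fixed component of a set defined by modular equations. For almost all $\nu$, the variety $Z_\nu$ then contradicts the choice of $(V_\nu,x_\nu)$.

\subsection{Two lemmas}

Let $t=(t_1,\dots,t_M)\in\Omega^M$, and let $\WW\subset\C^M$ be its locus over $\Qb$. For a set $I$ of indices, let $\operatorname{cl}(I)$ be the number of closeness classes among the $t_i$ with $i\in I$. Put
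$$
\df(I)=\operatorname{cl}(I)-\trdeg\bigl(\Qb(t)/\Qb(t_i:i\notin I)\bigr).
$$
This number depends only on $\WW$ and $I$, and not on the generic point $t$.

\begin{lemma}
\label{ldef}
Suppose that for almost all $\nu$ the point $t_\nu$ lies on an irreducible $A_\nu\subset\WW$ of defect at most $e$. Then $\df(I)\le e$ for some set $I$ which, for almost all $\nu$, contains the indices of all coordinates that are not constant on $A_\nu$.
\end{lemma}

\begin{proof}
Enlarge $A_\nu$ to $A'_\nu$ as in Section~\ref{sprem}. For almost all $\nu$, the set $I$ of non-constant coordinates on $A'_\nu$ is the same, and so are the modular equations giving $\langle A'_\nu\rangle$. These equations hold at $t$, so $\dim\langle A'_\nu\rangle\ge\operatorname{cl}(I)$. The variety $A'_\nu$ lies in the fibre through $t_\nu$ of the projection of $\WW$ to the coordinates outside $I$. As $t$ is generic, for almost all $\nu$ the dimension of this fibre is the transcendence degree in the definition of $\df(I)$.
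\end{proof}

Call an irreducible hypersurface in $\Omega^n$ \textsl{essential} if $n\ge2$, its equation involves all the variables, and it is not a curve $\Phi_N=0$.

\begin{lemma}
\label{lcount}
Let $V$ be an essential hypersurface and $\Sigma\subset V\cap\Omega_a^n$ an internal set. Suppose that there is $\kappa$ such that, for all $s,s'\in\Sigma$ and all $i$, the coordinates $s_i,s_i'$ are isogenous and $\deg(s_i,s'_i)\le(2d(s,s'))^\kappa$. Then $\Sigma$ is not Zariski dense in $V$.
\end{lemma}

\begin{proof}
Suppose that it is dense. Normalise one coefficient of the equation of $V$ to be $1$. Let $b$ be the list of all its coefficients, of length $m_0$. Put $m=2m_0+n$, and choose points $s^1,\dots,s^m\in\Sigma$ which are independent and generic over $\Qb(b)$. Let $t$ be the list of their $mn$ coordinates. These are pairwise distant, so $d(t)\to\infty$ by our hypothesis.

Let $I$ be a set of indices meeting exactly $q\ge1$ of the $m$ points. Over the field generated by $b$ and the other coordinates, the $t_i$ with $i\in I$ have transcendence degree $\#I-q$. Hence $\df(I)\ge q-m_0$. Any $m_0$ of the points determine $b$ by linear algebra, so $\df(I)=q$ if $q\le m-m_0$. Consequently
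\begin{equation}
\label{edef}
\df(I)\ge1,\qquad\text{and}\qquad\df(I)>n\quad\text{if }q=m.
\end{equation}

The locus $\WW$ of $t$ is defined over a fixed number field. Lift the conjugates of $t_\nu$ over this field to points $(\tau^a_i)$ of the $mn$-th power of the standard fundamental domain. There are $\gg d(t_\nu)$ of them. For each, $\tau^a_i=g^a_i\tau^1_i$, where the $g^a_i$ are integer matrices of positive determinant with entries $d(t_\nu)^{O(1)}$ \cite[Lemma 5.2]{HP12}.

Apply point counting to the definable set of pairs $(g,\tau)$, with real matrices $g^a_i$ of positive determinant, which satisfy these equations and $j(\tau)\in\WW$. For almost all $\nu$ we obtain a path $(g(u),\tau(u))$. Let $A_\nu$ be the Zariski closure of $j(\tau(u))$, $0<u<1$. It is irreducible, has positive dimension, and contains a conjugate of $t_\nu$. These conjugates again form a generic point of $\WW$.

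The functions $\tau^a_i(u)$ have transcendence degree at most $n+1$ over $\C$. By the Ax--Schanuel theorem, $A_\nu$ has defect at most $n$. Lemma~\ref{ldef} and~\eqref{edef} show that one of the $m$ points is constant along the path. But then all the $\tau^a_i(u)$ are algebraic over $\C(u)$, and $A_\nu$ has defect $0$. This contradicts Lemma~\ref{ldef} and~\eqref{edef}.
\end{proof}

We now start the proof of Theorem~\ref{thindep}. Let $x=(x_1,\dots,x_r)$ be a counterexample with $r$ minimal. Its locus $V$ over $\Omega_b$ is an essential hypersurface. Let $b$ be the list of coefficients of its equation, of length $m_0$. Each $x_i$ is algebraic over the field generated by $b$ and the other coordinates. Choose number fields $L$ of bounded degree, containing $b$, such that $G=\Gal(\Qb/L)$ stabilises the isogeny class of every $x_i$. Put
$$
d=d(x),\qquad H=2+\max_ih(x_i).
$$

\subsection{Small heights}

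Assume that $\log H=O(\log d)$. By~\eqref{emw}, the orbit $\Sigma=Gx$ satisfies the hypothesis of Lemma~\ref{lcount}. The polynomials of a given degree vanishing on $\Sigma$ form a space defined over $L$. Since $V$ is the locus of $x$ over $\Omega_b$, they all vanish on $V$. So $\Sigma$ is dense in $V$, which is a contradiction.

\subsection{Large heights}

Now assume that $\log d=o(\log H)$. Call an index $i$ \textsl{high} if $h(x_i)\ge H^\alpha$ for some fixed $\alpha>0$. We use one $\alpha$ for all high indices. High indices exist, and for them $x_i$ is not a singular modulus, by~\eqref{ecm}. For the other indices $h(x_i)\le H^{o(1)}$.

Fix an integer $m>r(m_0+1)$, and a number $\eta>0$ which will be chosen last.

\subsubsection{Conjugates at small distance}

Let $i$ be high. We use the notation of Subsection~\ref{sstrees} for the class of $x_i$. Call $\sigma\in G$ \textsl{$i$-short} if $\|\eps(\sigma)\|\le\eta\log H$. By Corollary~\ref{cshape}(\ref{i1}), such a $\sigma$ satisfies
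\begin{equation}
\label{eshort}
\deg(y,y^\sigma)\le H^{2\eta}\qquad\text{for every }y\in Gx_i.
\end{equation}
We claim that, for each $y\in Gx_i$, the number of distinct $y^\sigma$ with $\sigma$ being $i$-short tends to infinity.

If $\#W$ is bounded, then $G\cap\ker\eps$ has bounded index in $\Gal(\Qb/\Q)$, and the claim follows from $d(y)\to\infty$.

Let $\#W\to\infty$, and put $\ell=\frac12\eta\log H$. We first show that, for any fixed $k$, at least $k$ elements of $W$ have norm at most $\ell$. Applying~\eqref{emw} to two opposite elements of $\KK$ gives $\sum_{p\in P}\log p\le4\log H$. So the set $P'=\{p\in P:\log p\le\ell/(4k)\}$ omits only boundedly many primes of $P$. There are two cases.
\begin{itemize}
\item If $\sum_{p\in P'}\log p\le\ell$, we use $W\cap\F_2^{P'}$, which has bounded index in $W$.
\item Otherwise, for each $l=0,\dots,k-1$ there is a vector of $\F_2^{P'}$ whose norm is within $\ell/(4k)$ of $l\ell/k$. By Corollary~\ref{cshape}(\ref{i2}) it is within $o(\ell)$ of $W$. The $k$ elements of $W$ so obtained have distinct norms, all at most $\ell$.
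\end{itemize}
The subgroup $\eps(G)$ has bounded index in $W$. Taking differences inside one coset, we find unboundedly many elements of $\eps(G)$ of norm at most $2\ell$. They move $\hat y$ to distinct points, and the claim follows.

The number of $j$-invariants within a given isogeny degree of a given one is bounded. Hence, for each $y\in Gx_i$, there are $m$ elements $\sigma$, all $i$-short, for which the $y^\sigma$ are pairwise distant.

\subsubsection{An overdetermined system}

We construct a finite set $\mathcal S\subset Gx$. Start with $\mathcal S=\{x\}$, and treat the high indices $i$ in turn. For each $s\in\mathcal S$ choose $m$ elements as above, with $y=s_i$. Then replace $\mathcal S$ by the union of its images under all the chosen elements.

By~\eqref{eshort}, after the step for $i$ the following holds. For every $s\in\mathcal S$ there are $m$ points of $\mathcal S$ whose $i$-th coordinates are pairwise distant and are linked to $s_i$ by isogenies of degree at most $H^{4\eta}$. This property passes to unions of Galois translates. So the final set has it for all high $i$. The cardinality of the final set is bounded in terms of $m$ and $r$, independently of $\eta$.

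Let $t$ be the list consisting of $b$ and all coordinates of all points of $\mathcal S$. Let $\WW$ be its locus over $\Qb$. Let $I_0$ be the set of indices of the entries $s_i$ with $i$ high. Join two of these entries if they are linked by an isogeny of degree at most $H^{4\eta}$, and let $e\ge1$ be the number of connected components of this graph. Close entries are joined, and each component contains $m$ pairwise distant entries. So
$$
\operatorname{cl}(I_0)\ge me.
$$

Intersect $\WW$ with the modular equations given by the edges of the graph, and with the equations which fix the value of each entry $s_i$ with $i$ not high. Do this one equation at a time, always keeping a component through $t_\nu$. Let $A_\nu$ be the result. Then $\dim\langle A_\nu\rangle\le e+m_0$.

By the arithmetic B\'ezout theorem, a coordinate which is constant on $A_\nu$ has height at most $H^{C\eta}$, where $C$ depends only on $m$, $r$ and $m_0$. Choose $\eta<\alpha/C$. Then no coordinate with index in $I_0$ is constant on $A_\nu$. Lemma~\ref{ldef} gives a set $I\supset I_0$ with
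\begin{equation}
\label{efinal}
\df(I)\le e+m_0.
\end{equation}

On the other hand, choose points of $\mathcal S$ one after another, each having a high coordinate whose closeness class does not occur in the earlier points. Mark that class. A point has $r$ coordinates, so we can mark at least $\operatorname{cl}(I_0)/r$ classes. The marked coordinate of a point is algebraic over $b$ and the other coordinates of that point. These lie in classes which are either unmarked or marked earlier, because the coordinates of one point are pairwise distant and $b$ has bounded degree. By induction, all marked classes are algebraic over the unmarked ones. Therefore
$$
\df(I)\ge\frac{me}r>(m_0+1)e\ge e+m_0.
$$
This contradicts~\eqref{efinal}, and Theorem~\ref{thindep} is proved. \qed

\section{Proof of Theorems~\ref{thml} and~\ref{thfield}}
\label{sml}

We begin with Theorem~\ref{thml}. Take a counterexample for each $B=\nu$. We obtain a variety $V$ over $\Omega$ and the internal set $\Sigma=V\cap(\Lambda_1\times\dots\times\Lambda_n)$. It suffices to show that every component of the Zariski closure of $\Sigma$ is weakly special. Indeed, these finitely many components then give a covering of $\Sigma_\nu$ for almost all $\nu$.

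Suppose that some component is not weakly special. Among its non-constant coordinates, choose one from each group linked by modular equations. The chosen coordinates are algebraically dependent on the component. Project to a minimal dependent subset of them. After renaming, $V$ is an essential hypersurface, and $\Sigma\subset\Lambda_1\times\dots\times\Lambda_n$ is an internal dense subset of $V$.

\subsection{The case (a)}

By Corollary~\ref{cshape}(\ref{i4}), the sets $\Lambda_i\cap\Omega_b$ are countable. Take a countable field containing them, $\Qb$, and the $m_0$ coefficients of the equation of $V$. Choose $m_0+1$ points of $\Sigma$ which are independent and generic over this field. Their coordinates are pairwise distant and lie outside $\Omega_b$. By Theorem~\ref{thindep} they are algebraically independent over $\Qb$. But their transcendence degree is at most
$$
(m_0+1)(n-1)+m_0<(m_0+1)n,
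$$
which is a contradiction.

\subsection{The case (b)}

If $\Lambda_i$ has no complex multiplication, then its group $W$ has order less than $2^D$, by Corollary~\ref{cshape}(\ref{i1}). By Corollary~\ref{cshape}(\ref{i3}) and~\eqref{ecm}, the set $\Sigma$ is a union of at most $2^{nD}$ internal sets, each satisfying the hypothesis of Lemma~\ref{lcount}. None of them is dense in $V$, which is again a contradiction. Theorem~\ref{thml} is proved. \qed

\subsection{Values of rational functions}

To prove Theorem~\ref{thfield}, write $F=F_1/F_2$ in lowest terms, and let $V$ be the set $F_1=F(x)F_2$. The conjugates of $x$ over $L(F(x))$ lie on $V$. They belong to at most $D^n$ products of isogeny classes contained in $\JJ_D$. None of them lies on a weakly special subvariety of $V$ of positive dimension, since $x$ does not. So Theorem~\ref{thml}(a) bounds their number.

It remains to check the assumption for sums and products. On a weakly special curve the non-constant coordinates have the form $j(g\tau)$ with $g\in\mathrm{GL}_2^+(\Q)$. They all tend to infinity as $\tau\to i\infty$, which settles the product. For the sum, choose one of these coordinates, and a second one whose generic isogeny degree $N$ from the first is maximal. After a change of variable they are $j(\tau)$ and $j(N\tau)$. Every non-constant coordinate is then $j((a\tau+b)/c)$ with $ac\le N$. It either equals $j(N\tau)$ or grows more slowly as $\tau\to i\infty$. So the sum is not constant. \qed

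\end{document}
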